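\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\VV}{\mathbf{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tg}{\mathrm{tan}}
\newcommand{\ov}{\overline}
\newcommand{\Proof}{\noindent\textsc{Proof-} }
\newcommand{\cqfd}{$\hfill\Box$\medskip}

\begin{document}

\title{Global approximate controllability of the magnetohydrodynamic system by a mechanical force alone}
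\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Badra proved in 2014 the local exact controllability of the three-dimensional incompressible magnetohydrodynamic system with two localized controls, one in each equation. The known results for large data also act directly on the magnetic field, and they exclude no-slip walls. We consider an arbitrary smooth bounded domain with a no-slip, perfectly conducting wall, and we put no control in the induction equation. We prove that a force supported in an arbitrary open set steers, in an arbitrary time, any state with a non-zero magnetic field as close as desired in $H^1$ to any state with the same magnetic fluxes. Neither restriction can be removed. Combined with the local theory, this gives small-time global exact null controllability with two controls in simply connected domains. The trajectories are strong solutions. They are obtained by minimizing a least-squares functional along Newton directions, starting from rapidly oscillating initial guesses.
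\end{abstract}

\section{Introduction}

Let $\Omega$ be a bounded connected open subset of $\R^3$ with $C^\infty$ boundary and inward unit normal $\nu$. Fix a non-empty open set $\omega\subset\Omega$, a time $T>0$ and a resistivity $\kappa>0$, and write $Q_T=\Omega\times(0,T)$, $q_T=\omega\times(0,T)$, $\Sigma_T=\partial\Omega\times(0,T)$. We study the magnetohydrodynamic (MHD) system
\begin{equation}\label{mhd}
\left\{
\begin{aligned}
&y_t-\Delta y+(y\cdot\nabla)y-(B\cdot\nabla)B+\nabla p=f1_\omega,\quad \dv y=0 &&\text{in }Q_T,\\
&B_t+\kappa\curl\curl B=\curl(y\times B),\quad \dv B=0 &&\text{in }Q_T,\\
&y=0,\quad B\cdot\nu=0,\quad \curl B\times\nu=0 &&\text{on }\Sigma_T,\\
&(y,B)(\cdot,0)=(y_0,B_0) &&\text{in }\Omega.
\end{aligned}\right.
\end{equation}
Here $y$ is the velocity, $B$ is the magnetic field, and the force $f\in L^2(q_T)^3$ is the only \emph{control}. Let $L^r_\sigma$ be the space of divergence-free $L^r$ fields tangent to $\partial\Omega$, and set
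$$
\HH=L^2_\sigma\times L^2_\sigma,\qquad \VV=(H^1_0\cap L^2_\sigma)\times(H^1\cap L^2_\sigma).
$$
A solution $U=(y,B)$ is \emph{strong} if it belongs to $H^1(0,T;\HH)\cap L^2(0,T;H^2)$. It is then continuous with values in $\VV$.

The system is \emph{approximately controllable} from $U_0$ to $U_T$ in time $T$ if $U_T$ is a limit in $\VV$ of values at time $T$ of strong solutions issued from $U_0$. There are two evident obstructions. First, $B$ remains zero if $B_0=0$. Second, $\int_\Omega B\cdot k$ is constant in time for every $k$ in the finite-dimensional space
$$
\mathcal K=\{k\in L^2_\sigma:\ \curl k=0\}.
$$
These integrals are the magnetic fluxes; $\mathcal K=\{0\}$ when $\Omega$ is simply connected.

The local theory was initiated by Barbu, Hav\^arneanu, Popa and Sritharan \cite{BHPS}. Badra \cite{Badra} obtained local exact controllability to trajectories with two localized controls. We record the special case of the zero trajectory, which will be used only in Theorem \ref{th_null}.

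\begin{theorem}[\cite{Badra}]\label{th_badra}
Let $\Omega$ be simply connected and $T>0$. There is $\rho>0$ with the following property. If $U_0\in\VV$ and $\|U_0\|_{H^1}\le\rho$, there are $f,g\in L^2(q_T)^3$, with $g1_\omega$ divergence-free, such that \eqref{mhd}, with $g1_\omega$ added to the right-hand side of the induction equation, has a solution satisfying $U(T)=0$.
\end{theorem}

Much less is known for large data. On the torus, Galan \cite{Galan} proved approximate controllability with Fourier modes, which are not localized, acting in both equations. For the ideal system with boundary controls we refer to \cite{KNV,Rissel}. The work closest to ours is due to Rissel and Wang \cite{RW}, who extend the method of \cite{CMS} and obtain small-time global approximate controllability of the viscous system. Their result has three limitations. The walls carry Navier slip conditions. Both fields are controlled, on a part of each component of the boundary. Finally, an artificial pressure-like term may appear in the induction equation; they rule it out for planar simply connected domains and suitable friction coefficients. With no-slip walls, the result of \cite{CMSZ} for the Navier-Stokes system, motivated by a question of J.-L. Lions, concerns a rectangle and requires a small force distributed in the whole domain. We also mention \cite{KNRT}, where a controlled flow is used to enhance the relaxation of a passive scalar.

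Two questions are thus left open by these works. Is the genuine three-dimensional viscous MHD system globally controllable by localized controls? Can the magnetic field be controlled without acting on it? Our purpose is to answer both. We prove (Theorem \ref{th_main}) that the two obstructions above are the only ones:
\begin{quote}
\emph{for every $\Omega$, $\omega$ and $T$, system \eqref{mhd} is approximately controllable from $(y_0,B_0)\in\VV$ to $(y_T,B_T)\in\VV$ in time $T$ as soon as $B_0\neq0$ and $B_T-B_0\perp\mathcal K$.}
\end{quote}
Small-time global exact null controllability with two controls follows (Theorem \ref{th_null}).

To correct approximate solutions we use a local Newton argument, written in the least-squares form developed by Lemoine, Mar\'{\i}n-Gayte and M\"unch \cite{LMM} for the semilinear heat equation. They measure the defect in the equation by a functional $E$, and the linearized problem gives them a direction $Y^1$ with $E'\cdot Y^1=2E$. Critical points of $E$ are therefore zeros, and a uniform bound on $Y^1$ makes a line search along $-Y^1$ converge. In \cite{LMM} this bound holds everywhere because the nonlinearity is Lipschitz. For \eqref{mhd} we prove it near certain very large, rapidly oscillating fields, uniformly in their frequency, and we take these fields as initial guesses.

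The guesses are built as follows. A force in $\omega$ generates oscillating potential flows. On average, such flows transport the vorticity and the magnetic field by their Stokes drift, as in the theory of Craik and Leibovich \cite{CL}. We show that any curl of a compactly supported field is close to the drift of potential flows which are \emph{small near the wall}, so that their boundary layers are stable. This follows by duality from a unique continuation property. The drift lets us bring any small part of the fluid into $\omega$, modify it there and take it back, as in Coron's return method \cite{Coron}. Inside $\omega$, the magnetic field is modified by a fine helical twist followed by diffusion. This is a controlled form of Parker's dynamo mechanism \cite{Parker}, known as the $\alpha$-effect.

Other borrowed ideas are the enlargement of the set of controls by oscillations \cite{AS}, Runge approximation of potential flows \cite{GH}, the expansion of oscillatory boundary layers \cite{Riley}, and the use of an inversion and of harmonic exponentials in the linearized local Calder\'on problem \cite{DKSU}.

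Section \ref{sec_lin} contains the estimate for the linearized system, and Section \ref{sec_LS} the least-squares algorithm. The initial guesses are constructed in Section \ref{sec_guess}. The controllability theorems are proved in Section \ref{sec_control}, and Section \ref{sec_concl} lists what remains open.

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and scalar product of $L^2(\Omega)$, and $\|\cdot\|_r$ for the norm of $L^r(\Omega)$. The Leray projector is $\PP$, and $\PP^\perp=I-\PP$. For an open set $\OO$, $\mathcal V(\OO)$ is the space of divergence-free fields in $C_c^\infty(\OO)^3$. A field is \emph{admissible} if it is smooth on $\ov\Omega$, divergence-free and tangent to $\partial\Omega$. The bracket $[p,q]=(p\cdot\nabla)q-(q\cdot\nabla)p$ of two admissible fields equals $\curl(q\times p)$ and is admissible. An open ball $\omega_0$ with $\ov{\omega_0}\subset\omega$ is fixed throughout.

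\section{A uniform estimate for a linearized MHD system with large coefficients}\label{sec_lin}

Let $A(y,B)=(-\PP\Delta y,\kappa\curl\curl B)$. On the domain $D(A)$ of those $U\in\VV\cap H^2$ with $\curl B\times\nu=0$ on $\partial\Omega$, this operator is self-adjoint and non-negative in $\HH$. The norms $\|U\|+\|A^{1/2}U\|$ and $\|U\|+\|AU\|$ are equivalent to those of $H^1$ and $H^2$ (see \cite{ST}). For $U=(y,B)$, $U'=(y',B')$ and an admissible field $X$, called the \emph{drift}, set
\begin{align*}
\NN(U,U')&=\big(\PP[(y\cdot\nabla)y'-(B\cdot\nabla)B'],\ \PP[(y\cdot\nabla)B'-(B\cdot\nabla)y']\big),\\
G_XU&=\big(\PP(\curl y\times X),\ [X,B]\big).
\end{align*}
The vector product of two tangent fields is normal to the wall, so its curl is tangent. The second projection is therefore superfluous in $\NN(U,U)$ and in $\NN(U,U')+\NN(U',U)$. Thus \eqref{mhd} is the case $X=0$ of
\begin{equation}\label{drifted}
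U_t+AU+\NN(U,U)+G_XU=(\PP(f1_\omega),0).
\end{equation}
We use two classical facts.
\begin{itemize}
\item[(F1)] For an initial state in $\VV$ and a right-hand side in $L^2(0,T;\HH)$, there is a unique local strong solution. The set of data for which it exists on $[0,T]$ is open, and it depends continuously on them in $C([0,T];\VV)$. If the right-hand side is smooth, the solution is smooth on $\ov\Omega\times(0,T]$. See \cite{ST}; a smooth drift or a smooth tangential wall velocity changes nothing in the proofs.
\item[(F2)] Let $U_k,U\in\VV$ with $U_k\to U$ in $L^4$. The uncontrolled strong solutions issued from these states exist on a common interval $[0,t_0]$, and $U_k(t)\to U(t)$ in $\VV$ for $0<t\le t_0$. This is the local $L^r$ theory of \cite{GM}, which applies because both components of $-A$ generate analytic semigroups on $L^r_\sigma$ \cite{Giga,Miyakawa}.
\end{itemize}

Let $\delta$ be the distance to $\partial\Omega$ and $N=\{x\in\Omega:\delta(x)<\delta_0\}$. We take $\delta_0$ so small that $\delta$ is smooth on $\ov N$ and that $\OO=\Omega\setminus\ov N$ is connected and contains $\ov{\omega_0}$. In $N$ we put $\nu=\nabla\delta$ and $g_\tg=g-(g\cdot\nu)\nu$. Constants may depend on $\Omega$, $\kappa$, $\omega_0$ and $\delta_0$. Coefficients will be measured by
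$$
|u|_*=\|u\|_\infty+\sup\big\{\|(h\cdot\nabla)u\|:\ h\in H^1\cap L^2_\sigma,\ \|h\|_{H^1}\le1\big\}.
$$
Clearly $|u|_*\le C\|u\|_{C^1}$. If $W(x,z)$ vanishes for $\delta(x)\ge\delta_0/2$, Hardy's inequality applied to $h\cdot\nu$ gives, uniformly in $\eps>0$,
\begin{equation}\label{hardy}
|W(\cdot,\delta/\eps)|_*\le C\sup_{x,z}\big(|W|+|\nabla_xW|+z|\partial_zW|\big).
\end{equation}

Let $0<\eps^2\le T\le1$. We introduce the spaces
$$
\A_0=\{Y\in H^1(0,T;\HH)\cap L^2(0,T;D(A)):Y(0)=0\},\qquad \F=L^2(0,T;\HH),
$$
with the norms
$$
\|Y\|_{\A_0}^2=\eps^{-1}|Y|_0^2+\eps|Y|_1^2,\qquad \|r\|_\F^2=\int_0^T\big(\eps^{-1}\|r\|_-^2+\eps\|r\|^2\big),
$$
where $|Y|_j^2=\sup_t\|Y\|_{H^j}^2+\int_0^T\|Y\|_{H^{j+1}}^2$ and $\|r\|_-=\|(A+T^{-1})^{-1/2}r\|$. Note that
\begin{equation}\label{dual}
\|\PP r\|_-\le\sqrt T\,\|r\|,\qquad \|\PP r\|_-\le C\|r\|_{6/5}.
\end{equation}
Interpolation between $L^2$ and $H^1$ gives
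\begin{equation}\label{L34}
\sup_t\|Y\|_3\le C\|Y\|_{\A_0},\qquad \sup_t\|Y\|_4\le C\eps^{-1/4}\|Y\|_{\A_0}.
\end{equation}
Moreover $\|\NN(Y,Y')\|\le C\|Y\|_3\|Y'\|_{H^2}$ and, after an integration by parts, $\|\NN(Y,Y')\|_-\le C\|Y\|_3\|Y'\|_{H^1}$. Hence
\begin{equation}\label{bilinear}
\|\NN(Y,Y')\|_\F\le c_0\|Y\|_{\A_0}\|Y'\|_{\A_0}
\end{equation}
with $c_0$ independent of $\eps$ and $T$.

Let $\ov y$, $\ov B$, $X$ be smooth on $\ov{Q_T}$ and admissible at each time. The linearization of \eqref{drifted} at $\ov U=(\ov y,\ov B)$ is
$$
LY=Y_t+AY+\NN(\ov U,Y)+\NN(Y,\ov U)+G_XY.
$$
It is a first-order perturbation of $\partial_t+A$, hence a bijection from $\A_0$ onto $\F$.

\begin{prop}\label{prop_lin}
There is $\eta_0\in(0,1)$ such that, for every $M\ge1$, there is $K>0$ with the following property. Assume that $M\eps\le\eta_0$, that $|\ov B|_*\le M$, and that one of the following conditions holds on $[0,T]$.
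\begin{itemize}
\item[(a)] $X=0$ and $\ov y=\xi_t+\zeta_t+y'$, where $\xi,\zeta$ are smooth, $\zeta=0$ for $\delta\ge\delta_0/2$, and
\begin{gather*}
|y'|_*+\eps^{-1}\|\xi\|_{C^1}+\eps\|\xi_t\|_{C^1}\le M,\\
\eps\|\xi_t\|_{L^\infty(N)}+\eps^{-1}|\zeta|_*+\eps|\zeta_t|_*+\|\delta^2\nabla\zeta_t\|_\infty\le\eta_0 .
\end{gather*}
\item[(b)] $T=\eps^2$, $X=0$ in $N$, and $|\ov y|_*+\eps^2\|X\|_{C^2}\le M$.
\end{itemize}
Then $\|Y\|_{\A_0}\le K\|LY\|_\F$ for all $Y\in\A_0$.
\end{prop}

It is essential that $\eta_0$ does not depend on $M$: the oscillation has to be small only near the wall.

\medskip
\Proof Write $Y=(w,h)$, $r=LY$ and $\NN_1Y=\NN(\ov U,Y)+\NN(Y,\ov U)$. The constants $C$ do not depend on $M$, while the constants $C_M$ may. We have
\begin{equation}\label{N1}
\|\NN_1Y\|\le C(|\ov y|_*+|\ov B|_*)\|Y\|_{H^1}.
\end{equation}
For $h,k\in H^1\cap L^2_\sigma$ let $I_u(h,k)=((h\cdot\nabla)u,k)$. Since $I_u(k,h)=-((k\cdot\nabla)h,u)$,
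\begin{equation}\label{Iu}
\begin{gathered}
|I_u(h,k)|\le C\|u\|_{C^1}\|h\|\|k\|,\\
|I_u(h,k)|+|I_u(k,h)|\le C|u|_*\|h\|_{H^1}\|k\|_{L^2(\supp u)}.
\end{gathered}
\end{equation}

\emph{Case (a).} The transport by $\ov y$ is skew-symmetric, so the energy identity reads
\begin{equation}\label{energy}
\tfrac12\tfrac{d}{dt}\|Y\|^2+\|A^{1/2}Y\|^2=(r,Y)-I_{\xi_t+\zeta_t}(w,w)+I_{\xi_t+\zeta_t}(h,h)+O(M\|Y\|\|Y\|_{H^1}).
\end{equation}
As $w$ vanishes on the wall, $|I_{\zeta_t}(w,w)|\le\eta_0\|w/\delta\|^2\le C\eta_0\|Y\|_{H^1}^2$. We remove the other large terms by modifying the energy. The operator $\Pi=(1+\eps^2A)^{-1}$ acts on each component separately and is uniformly bounded on $\HH$ and on $\VV$. By the spectral theorem,
\begin{equation}\label{Pi}
\eps\|\Pi Y\|_{H^1}\le C\|Y\|,\qquad \|Y-\Pi Y\|=\eps^2\|\Pi AY\|\le C\eps\|Y\|_{H^1},\qquad \eps\|\Pi r\|\le\|r\|_- .
\end{equation}
Set
$$
e=\tfrac12\|Y\|^2+I_\xi(\Pi w,\Pi w)-I_{\xi+\zeta}(\Pi h,\Pi h).
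$$
By \eqref{Iu} and \eqref{Pi}, $|e-\frac12\|Y\|^2|\le C(M\eps+\eta_0)\|Y\|^2\le\frac14\|Y\|^2$ for small $\eta_0$.

In $e'$, the terms where the derivative falls on $\xi$ or $\zeta$ combine with those of \eqref{energy} into differences of the form
$$
I_u(k,k)-I_u(\Pi k,\Pi k)=I_u(k-\Pi k,k)+I_u(\Pi k,k-\Pi k).
$$
These are bounded by $CM\|Y\|\|Y\|_{H^1}$ for $u=\xi_t$, and by $C\eta_0\|Y\|_{H^1}^2$ for $u=\zeta_t$.

Next, the equation, \eqref{N1} and \eqref{Pi} give $\eps\|\Pi Y_t\|\le\|r\|_-+CM\|Y\|_{H^1}$. The terms $I_\xi$ which contain $\Pi Y_t$ are thus bounded by $CM(\|r\|_-+M\|Y\|_{H^1})\|Y\|$.

For the terms $I_\zeta$ which contain $\Pi h_t$ we need a local estimate. Let $\chi_1$ be a cut-off function equal to $1$ for $\delta\le\delta_0/2$ and to $0$ outside $N$. The second component of $\NN_1Y$ is $g=[\ov y,h]+[w,\ov B]$. Since $\eps|\ov y|\le3$ in $N$ and $M\eps\le1$,
$$
\eps\|\chi_1g\|+\eps^2\|g\|\le C(\|Y\|_{H^1}+M\|Y\|).
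$$
The field $k=\Pi g$ solves $k+\kappa\eps^2\curl\curl k=g$, with $\curl k\times\nu=0$ on the wall. Multiplication by $\chi_1^2k$ gives $\|\chi_1k\|^2\le\|\chi_1g\|\|\chi_1k\|+C\eps^2\|k\|^2$, and so $\|\chi_1\Pi g\|\le\|\chi_1g\|+C\eps\|g\|$. It follows that
$$
\eps\|\chi_1\Pi h_t\|\le C(\|r\|_-+\|Y\|_{H^1}+M\|Y\|).
$$
By \eqref{Iu}, the terms in question are at most $C\eta_0\|Y\|_{H^1}$ times this quantity. Altogether,
$$
e'+\|A^{1/2}Y\|^2\le C\eta_0\|Y\|_{H^1}^2+CM^2\|Y\|\|Y\|_{H^1}+CM\|r\|_-\big(\|Y\|_{H^1}+T^{-1/2}\|Y\|\big).
$$
We fix $\eta_0$ so that the first term on the right can be absorbed. Then $e'+c\|Y\|_{H^1}^2\le C_M(T^{-1}e+\|r\|_-^2)$ for some $c>0$, and Gronwall's lemma yields
\begin{equation}\label{low}
|Y|_0^2\le C_M\int_0^T\|r\|_-^2 .
\end{equation}
Maximal regularity for $Y_t+AY=r-\NN_1Y$ and \eqref{N1} give
\begin{equation}\label{high}
|Y|_1^2\le C_M\Big(\int_0^T\|r\|^2+\eps^{-2}|Y|_0^2\Big).
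\end{equation}
The result follows from \eqref{low} and \eqref{high}.

\emph{Case (b).} We have $(G_XY,Y)=I_X(w,w)-I_X(h,h)=O(MT^{-1}\|Y\|^2)$, so the usual energy estimate gives \eqref{low}. We claim that
\begin{equation}\label{GA}
|(G_XY,AY)|\le CM\eps^{-2}\big(\|Y\|_{H^1}^2+\|Y\|\|AY\|\big).
\end{equation}
For the magnetic component $\kappa([X,h],-\Delta h)$, integrate by parts and use that $X$ is divergence-free with compact support. For the velocity, write $-\PP\Delta w=\curl\curl w+\nabla\pi$. The function $\pi$ is harmonic, so $\|\nabla\pi\|_{H^1(\OO)}\le C\|\nabla\pi\|\le C\|AY\|$. Now \eqref{GA} follows from
\begin{gather*}
(\curl w\times X,\curl\curl w)=-I_X(\curl w,\curl w),\\
(\curl w\times X,\nabla\pi)=(w,\curl(X\times\nabla\pi)).
\end{gather*}
We multiply the equation by $AY$ and use \eqref{N1}, \eqref{GA} and $\eps^{-4}\int_0^T\|Y\|^2\le\eps^{-2}|Y|_0^2$. This gives \eqref{high}. \cqfd

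\section{The least-squares functional and a convergent minimizing sequence}\label{sec_LS}

Let $\ov U$ and $X$ be as above, with $\curl\ov B\times\nu=0$ on the wall, and let $f$ be given. On the affine space $\A=\ov U+\A_0$, which encodes the initial and boundary conditions, define
$$
E(U)=\tfrac12\|F(U)\|_\F^2,\qquad F(U)=U_t+AU+\NN(U,U)+G_XU-(\PP(f1_\omega),0).
$$
Here $A$ stands for the differential expression, so that a tangential wall velocity $\ov y|_{\partial\Omega}$ is allowed. The zeros of $E$ are the strong solutions of \eqref{drifted} with the initial state and the wall velocity of $\ov U$.

Following \cite{LMM}, we associate with $U\in\A$ the solution $Y^1\in\A_0$ of the linearized problem $F'(U)Y^1=F(U)$. It satisfies
\begin{equation}\label{descent}
F(U-\lambda Y^1)=(1-\lambda)F(U)+\lambda^2\NN(Y^1,Y^1),
\end{equation}
and in particular $E'(U)\cdot Y^1=2E(U)$. The algorithm is
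\begin{equation}\label{algo}
U^{(0)}=\ov U,\qquad U^{(k+1)}=U^{(k)}-\lambda_kY^1_k,\qquad \lambda_k\in\operatorname*{argmin}_{\lambda\in[0,1]}E(U^{(k)}-\lambda Y_k^1),
\end{equation}
where $Y^1_k$ is associated with $U^{(k)}$.

\begin{prop}\label{prop_LS}
Assume that $\|Y\|_{\A_0}\le K\|LY\|_\F$ on $\A_0$ and that $16c_0K^2\|F(\ov U)\|_\F\le1$. Then the sequence \eqref{algo} is well defined and converges to a zero $U$ of $E$. The residuals decay quadratically, and
$$
\|U-\ov U\|_{\A_0}\le3K\|F(\ov U)\|_\F .
$$
\end{prop}
\Proof The space $\A_0$ is complete for the norm $\|Y\|_L=\|LY\|_\F$. By \eqref{bilinear}, $\|\NN(Y,Y')\|_\F\le c\|Y\|_L\|Y'\|_L$ with $c=c_0K^2$. If $\|U-\ov U\|_L\le1/(4c)$, then $F'(U)-L$ has norm at most $1/2$. In that case $Y^1$ exists and $\|Y^1\|_L\le2\|F(U)\|_\F$.

Let $e_k=\|F(U^{(k)})\|_\F$. As long as the iterates stay in this ball, \eqref{descent} gives
$$
e_{k+1}\le\min_{\lambda\in[0,1]}(1-\lambda+4c\lambda^2e_k)\,e_k\le4ce_k^2\le e_k/4 .
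$$
Then $\|U^{(k+1)}-\ov U\|_L\le2\sum_{j\le k}e_j\le\frac83e_0\le1/(6c)$, so they never leave it. The series $\sum\lambda_kY^1_k$ converges absolutely, and $F$ vanishes at the limit. \cqfd

Propositions \ref{prop_lin} and \ref{prop_LS} and the second inequality of \eqref{L34} give at once the form in which the method will be applied.

\begin{prop}\label{prop_corr}
Consider a family $(\ov U,X,f)$ indexed by $\eps$, with $\ov U(t)\in D(A)$, which satisfies the assumptions of Proposition \ref{prop_lin} with $M$ independent of $\eps$. Assume that $\|F(\ov U)\|_\F=O(\eps^{1/3})$. For small $\eps$, the sequence \eqref{algo} converges to a strong solution $U$ of \eqref{drifted} such that $U(0)=\ov U(0)$ and $\sup_t\|U-\ov U\|_4=O(\eps^{1/12})$.
\end{prop}

\section{Construction of the initial guesses}\label{sec_guess}

\subsection{Brackets of potential flows which are small near the wall}

For an open set $\OO'\subset\Omega$, let $\mathcal P(\OO')=\{\PP\varphi:\varphi\in C_c^\infty(\OO')^3\}$. Its elements are admissible, and they are gradients of harmonic functions outside $\supp\varphi$. We begin with a unique continuation property.

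\begin{lemma}\label{lem_uc}
Let $\alpha$ be a continuous linear form on $H^3(\Omega)^3$ which vanishes on $\mathcal V(\omega_0)$ and satisfies
\begin{equation}\label{alpha}
|\alpha([p,q])|\le C\|p\|_{H^{13}(N)}\|q\|_{H^{13}(N)}\qquad\forall p,q\in\mathcal P(\omega_0).
\end{equation}
Then $\alpha(\curl\Psi)=0$ for all $\Psi\in C_c^\infty(\OO)^3$.
\end{lemma}
\Proof The formula $w(\Psi)=\alpha(\curl\Psi)$ defines a divergence-free vector distribution on $\R^3$. It is supported in $\ov\Omega$ and vanishes in $\omega_0$, and \eqref{alpha} is a bound on $|w(p\times q)|$.

Let $\OO_1$ be the connected component of $\OO\setminus\supp w$ which contains $\omega_0$, and suppose that $\OO_1\ne\OO$. Take a point of $\OO_1$ close enough to $\partial\OO_1\cap\OO$. The largest open ball centered at this point and disjoint from $\supp w$ lies in $\OO_1$, has its closure in $\OO$, and touches $\supp w$ at a point $e_1$. After a translation and a dilation, it is the unit ball. Let $D$ be the concentric ball of radius $1/2$, and choose $r<1$ such that $|x|\ge1/r$ on $\ov N$.

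\emph{Step 1: \eqref{alpha} holds on $\mathcal P(D)$.} Let $\OO_2$ be a connected open set, relatively compact in $\OO_1$, which contains $D$ and meets $\omega_0$. Both sides of \eqref{alpha} are continuous in $p$ and $q$ for the norm of $H^{13}(\Omega\setminus\ov{\OO_2})$. It suffices to show that $\mathcal P(\OO_2\cap\omega_0)$ is dense in $\mathcal P(\OO_2)$ for this norm.

Let $\mu$ be a continuous linear form which vanishes on the first space. The distribution $\varphi\mapsto\mu(\PP\varphi)$ on $\OO_2$ vanishes on gradients, since $\PP\nabla=0$. It also vanishes on curls, since $\PP\curl\Psi=\curl\Psi$ is supported in $\OO_2$. Hence it is harmonic. Being zero in $\OO_2\cap\omega_0$, it is zero in $\OO_2$, and the Hahn-Banach theorem gives the density.

\emph{Step 2: exponential test fields.} Let $x^*=x/|x|^2$. For $k\in\mathbb C^3$ with $k\cdot k=0$, the function $\phi_k=|x|^{-1}e^{k\cdot x^*}$ is harmonic outside the origin. Fix $\varrho\in C_c^\infty(D)$ of integral one, and solve
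$$
\Delta\theta_k=c_k\varrho\ \text{ in }\Omega,\qquad \partial_\nu\theta_k=\partial_\nu\phi_k\ \text{ on }\partial\Omega,
$$
the constant $c_k$ being given by the compatibility condition. Let $\pi$ be a smooth function equal to $\phi_k-\theta_k$ outside a compact subset of $D$. Then $\Delta\pi\in C_c^\infty(D)$ has integral zero, so $\Delta\pi=\dv\varphi$ for some $\varphi\in C_c^\infty(D)^3$. The field $p_k=-\PP\varphi=\nabla\pi-\varphi$ belongs to the complexification of $\mathcal P(D)$, and $\nabla\phi_k=p_k+\nabla\theta_k$ outside $D$. Therefore
$$
w(\nabla\phi_k\times\nabla\phi_{k'})=w(p_k\times p_{k'})+w(\nabla\theta_k\times\nabla\phi_{k'})+w(p_k\times\nabla\theta_{k'}).
$$
Assume that $|\operatorname{Re}k|,|\operatorname{Re}k'|\le s$, so that $|k|,|k'|\le\sqrt2s$. The following bounds hold up to powers of $1+s$. The derivatives of $\phi_k$ are $O(e^{rs})$ on $\ov N$. By elliptic regularity, so are those of $\nabla\theta_k$ on the whole of $\ov\Omega$. For any $\sigma>0$, the derivatives of $\phi_k$ are $O(e^{(1+\sigma)s})$ near $\supp w$. We apply Step 1 to the first term above and the continuity of $w$ to the other two. For a fixed $r'\in(\frac{1+r}2,1)$ we obtain
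\begin{equation}\label{expbound}
|w(\nabla\phi_k\times\nabla\phi_{k'})|\le Ce^{2r's}.
\end{equation}

\emph{Step 3: a support argument.} We have
$$
2\nabla\phi_k\times\nabla\phi_{k'}=\curl\Big(|x|^{-2}e^{(k+k')\cdot x^*}\nabla\big((k'-k)\cdot x^*\big)\Big).
$$
The Jacobian matrix of the inversion is $|x|^{-2}J$, where $J=I-2x\otimes x/|x|^2$. Let $j$ be the pull-back by the inversion of $\curl w$, regarded as a $1$-form. It is a compactly supported distribution, and $j(\Psi)=(\curl w)(|x|^{-4}J\,\Psi(x^*))$. If $\widehat j(m)\in\mathbb C^3$ denotes the result of testing $j$ against $e^{m\cdot x}$, then
$$
2w(\nabla\phi_k\times\nabla\phi_{k'})=\widehat j(k+k')\cdot(k'-k).
$$
Complete $e_1$ to any direct orthonormal basis, fix $\lambda\in\R$, and let $m=se_1+i\lambda e_2$ with $s\to+\infty$. The two vectors
$$
c=i\sqrt{s^2-\lambda^2}\,e_3\qquad\text{and}\qquad c=i\,e_3\times m=\lambda e_1+ise_2
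$$
satisfy $c\cdot m=0$ and $c\cdot c=-m\cdot m$. We may thus take $k=(m-c)/2$ and $k'=(m+c)/2$, whose real parts have length at most $(s+|\lambda|)/2$. By \eqref{expbound}, $s\,\widehat j(m)\cdot e_3$ and $\widehat j(m)\cdot(e_3\times m)$ are $O(e^{r's})$. Hence $m\times\widehat j(m)=O(e^{r's})$.

The vector $-m\times\widehat j(m)$ is the Laplace transform in $x_1=x\cdot e_1$ of the Fourier transform of $\curl j$ in the other two variables. A compactly supported distribution on $\R$ whose Laplace transform is $O(e^{r's})$ as $s\to+\infty$ vanishes on $(r',\infty)$. Indeed, the Phragm\'en-Lindel\"of principle in two quadrants bounds the transform by $C(1+|s|)^ne^{r'\operatorname{Re}s}$ for $\operatorname{Re}s\ge0$, and the Paley-Wiener-Schwartz theorem applies.

The vector $\lambda e_2$ is arbitrary in $e_1^\perp$, so $\curl j=0$ in $\{x_1>r'\}$. This is a neighborhood of $e_1=e_1^*$. Pull-backs preserve closed forms, so $\Delta w=-\curl\curl w=0$ near $e_1$. Thus $w$ is analytic near $e_1$. It vanishes in the unit ball, hence near $e_1$, which contradicts $e_1\in\supp w$. \cqfd

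\begin{prop}\label{prop_dens}
Let $Z\in\curl C_c^\infty(\OO)^3$ and $\eta>0$. There are $Z_0\in\mathcal V(\omega_0)$ and finitely many $p_j,q_j\in\mathcal P(\omega_0)$ such that $Z'=Z_0+\sum_j[p_j,q_j]$ satisfies
$$
\|Z'-Z\|_{C^1(\ov\Omega)}\le\eta,\qquad \sum_j\big(\|p_j\|_{C^4(\ov N)}+\|q_j\|_{C^4(\ov N)}\big)\le\eta .
$$
\end{prop}
\Proof Let $\eta'>0$. Let $\mathcal C$ be the closure in $H^3$ of the set of all fields $Z_0+\sum_j[p_j,q_j]$ such that
$$
\sum_j\|p_j\|_{H^{13}(N)}\|q_j\|_{H^{13}(N)}\le\eta'.
$$
It is convex and symmetric. The least-squares functional $S\mapsto\frac12\|Z-S\|_{H^3}^2$ has a minimizer $S_*$ on $\mathcal C$. With $\alpha=(Z-S_*,\cdot)_{H^3}$, the absence of a descent direction at $S_*$ means that $\alpha\le\alpha(S_*)$ on $\mathcal C$. Hence $\alpha(S_*)\ge0$, $\alpha$ vanishes on $\mathcal V(\omega_0)$, and \eqref{alpha} holds. Lemma \ref{lem_uc} gives $\alpha(Z)=0$, so that
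$$
\|Z-S_*\|_{H^3}^2=\alpha(Z)-\alpha(S_*)\le0 .
$$
Thus $Z\in\mathcal C$. Since $H^3\subset C^1$, we may choose a finite sum $Z'$ which satisfies the first inequality.

It remains to rearrange this sum. By analyticity, an element of $\mathcal P(\omega_0)$ which vanishes in $N$ belongs to $\mathcal V(\omega_0)$, and so do its brackets. After changing $Z_0$, we may therefore assume that $\|\cdot\|_{H^{13}(N)}$ is a norm on the span of the $p_j$. Choose a basis $(p'_i)$ of this span which is orthonormal in $H^{13}(N)$ and orthogonal in $H^6(N)$, with $\mu_i=\|p_i'\|_{H^6(N)}$ non-increasing. By the min-max principle, $\mu_i$ is at most the $i$-th singular value of the embedding $H^{13}(N)\subset H^6(N)$. Hence $\mu_i\le Ci^{-7/3}$. Now
$$
\sum_j[p_j,q_j]=\sum_i[p_i',q_i'],\qquad q_i'=\sum_j(p_j,p_i')_{H^{13}(N)}\,q_j,\qquad \|q_i'\|_{H^{13}(N)}\le\eta'.
$$
Multiply $p_i'$ and divide $q_i'$ by $\sqrt{\eta'/\mu_i}$. Both then have norm at most $\sqrt{\eta'\mu_i}$ in $H^6(N)\subset C^4(\ov N)$. Since $\sum i^{-7/6}<\infty$, the second inequality holds if $\eta'$ was chosen small enough. \cqfd

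\subsection{A large drift or a large force during a short time}

Let $\chi\in C^\infty(\ov\Omega)$ be equal to $1$ near $\partial\Omega$ and to $0$ for $\delta\ge\delta_0/2$. A \emph{profile} is a smooth function $W(x,z)$, $z\ge0$, which vanishes for $\delta(x)\ge\delta_0/2$ and decays exponentially in $z$ with all its derivatives. It may also depend on time variables. We denote by $W|_0$ its value at $z=0$. When a profile occurs in a field on $\Omega$, it is evaluated at $z=\delta(x)/\eps$, so that
\begin{equation}\label{chain}
\nabla=\nabla_x+\eps^{-1}\nu\,\partial_z,\qquad \Delta=\Delta_x+\eps^{-1}(2\nu\cdot\nabla_x+\Delta\delta)\partial_z+\eps^{-2}\partial_z^2 .
\end{equation}
A profile is \emph{tangential} if $W\cdot\nu=0$ everywhere. We then put
$$
RW=\curl_x\Big(\nu\times\int_z^\infty W\Big).
$$
The fields $W+\eps RW=\eps\curl(\nu\times\int_z^\infty W)$ and $RW|_0$ are divergence-free.

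A volume-preserving diffeomorphism $\Phi$ acts on $1$-forms and on vector fields by
$$
\Phi_\sharp a=(\nabla\Phi^{-1})^{\top}\,a\circ\Phi^{-1},\qquad \Phi_*B=(\nabla\Phi\,B)\circ\Phi^{-1}.
$$
The map $\Phi_\sharp$ preserves gradients, and $\curl\Phi_\sharp a=\Phi_*\curl a$. Let $\LL_Za=\curl a\times Z+\nabla(a\cdot Z)$ be the Lie derivative of a $1$-form. If $\Phi^s$ is the flow of $Z$, then $\partial_s\Phi^s_\sharp a=-\LL_Z\Phi^s_\sharp a$ and $\partial_s\Phi^s_*B=-[Z,\Phi^s_*B]$.

We call a state \emph{regular} if it is the value at a positive time of an uncontrolled strong solution of \eqref{mhd}. Fix a smooth function $\vartheta$ on $[0,1]$, equal to $0$ near $0$ and to $1$ near $1$.

\begin{prop}\label{prop_fast}
Let $(y_0,B_0)$ be regular. Let $Z\in\curl C_c^\infty(\OO)^3$ and $\varphi\in C_c^\infty(\omega)^3$, one of the two being zero. Set $\theta(t)=\eps^{-2}\vartheta'(t/\eps^2)$, $X=\theta Z$ and $f=\theta\varphi$. For small $\eps$, \eqref{drifted} has a smooth solution $U$ on $[0,\eps^2]$ issued from $(y_0,B_0)$, and
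$$
U(\eps^2)\to\big(\PP(\Phi^1_\sharp y_0+\varphi),\ \Phi^1_*B_0\big)\quad\text{in }L^4\quad\text{as }\eps\to0.
$$
\end{prop}
\Proof Let $s=t/\eps^2$. The fields $u=\PP(\Phi_\sharp^{\vartheta(s)}y_0+\vartheta(s)\varphi)$ and $h=\Phi_*^{\vartheta(s)}B_0$ solve
$$
\partial_s(u,h)+\vartheta'G_Z(u,h)=\vartheta'(\PP\varphi,0),
$$
and $h=B_0$ in $N$. Let $W$ be the tangential profile defined by
$$
\partial_sW=\partial_z^2W,\qquad W|_{s=0}=0,\qquad W|_0=-\chi(u-y_0)_\tg .
$$
It is smooth because its boundary value vanishes near $s=0$. We take the initial guess
$$
\ov U=\big(u+W+\eps RW-\eps RW|_0,\ h\big).
$$
It has values in $D(A)$, and it satisfies condition (b) of Proposition \ref{prop_lin} by \eqref{hardy}. The corrections to $u$ are supported in $N$, where $Z=0$. By \eqref{chain}, all terms of order $\eps^{-2}$ in $F(\ov U)$ cancel, and $\sup_t\|F(\ov U)\|\le C/\eps$. Since $T=\eps^2$, \eqref{dual} gives $\|F(\ov U)\|_\F\le C\eps^{1/2}$.

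Proposition \ref{prop_corr} applies, and $\|\ov U-(u,h)\|_4=O(\eps^{1/4})$. Near $t=0$ the solution continues an uncontrolled one, so it is smooth on $[0,\eps^2]$ by (F1). \cqfd

\subsection{Replacement of the drift by an oscillating control}

\begin{prop}\label{prop_osc}
Let $T\le1$, $Z\in\curl C_c^\infty(\OO)^3$ and $\theta\in C_c^\infty(0,T)$. Let $U_*$ be a smooth solution of \eqref{drifted} on $\ov{Q_T}$, with values in $D(A)$, for $X=\theta Z$ and $f=0$. Then $U_*(T)$ is a limit in $L^4$ of values at time $T$ of strong solutions of \eqref{mhd} issued from $U_*(0)$.
\end{prop}
\Proof We fix a small $\eta>0$, let $\eps\to0$, and only then let $\eta\to0$. All functions of the fast time $\tau=t/\eps^2$ will be trigonometric polynomials with a common period. We denote by $\langle g\rangle$ the mean in $\tau$, by $\widetilde g=g-\langle g\rangle$ the oscillating part, and by $\partial_\tau^{-1}\widetilde g$ its primitive of mean zero.

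\emph{Step 1: the oscillation.} Take $p_j,q_j,Z_0,Z'$ from Proposition \ref{prop_dens}. Choose distinct rational numbers $n_j\in[1,2]$ and a function $\theta_0\in C_c^\infty(0,T)$, independent of $\eta$, with $\theta_0\theta=\theta$. Set
$$
\beta=\sum_j\sqrt{2/n_j}\,\big(\theta_0\,p_j\cos n_j\tau+\theta\,q_j\sin n_j\tau\big),\qquad b=\partial_\tau\beta .
$$
The Stokes drift is
$$
S=\tfrac12\langle[\beta,b]\rangle=\theta\sum_j[p_j,q_j]=\theta(Z'-Z_0).
$$
The operator $\LL_b\LL_\beta+\LL_\beta\LL_b=\partial_\tau(\LL_\beta^2)$ has mean zero, and $\LL_b\LL_\beta-\LL_\beta\LL_b=\LL_{[b,\beta]}$. The same holds for the action on vector fields. Hence, for $a$ and $h$ independent of $\tau$,
\begin{equation}\label{average}
\langle\LL_b\LL_\beta a\rangle=-\LL_Sa,\qquad \langle[b,[\beta,h]]\rangle=-[S,h].
\end{equation}

\emph{Step 2: the layer equations.} We look for $\ov y=y^i+y^b$ in the form
$$
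y^i=\sum_{k=-1}^2\eps^ku_k(x,t,\tau),\qquad y^b=\sum_{k=-1}^2\eps^k(W_k+\eps RW_k),\qquad u_{-1}=b,
$$
with divergence-free fields $u_k$ and tangential profiles $W_k$. Put $W_{-2}=0$ and $g_k=u_k+RW_{k-1}|_0$. We require
\begin{equation}\label{bc}
g_k\cdot\nu=0\ \text{ and }\ g_k+W_k|_0=0\ \text{ on }\partial\Omega,\qquad RW_2|_0=0 .
\end{equation}
Then $\ov y=0$ on the wall. Moreover $g_k\cdot\nu=\delta m_k=\eps zm_k$ in $N$, with $m_k$ smooth, and therefore
\begin{equation}\label{normal}
\ov y\cdot\nu=\sum_{k=0}^3\eps^k\gamma_k,\qquad \gamma_k=zm_{k-1}+(RW_{k-1}-RW_{k-1}|_0)\cdot\nu .
\end{equation}
We insert \eqref{normal} in $(\ov y\cdot\nabla)y^b=(\ov y\cdot\nabla_x)y^b+\eps^{-1}(\ov y\cdot\nu)\partial_zy^b$ and use \eqref{chain}. For some $c>0$, we get
\begin{equation}\label{layer}
\begin{aligned}
&y^b_t-\Delta y^b+(\ov y\cdot\nabla)y^b+(y^b\cdot\nabla)y^i\\
&\qquad=\sum_{k=-1}^1\eps^{k-2}\big((\partial_\tau-\partial_z^2)W_k+F_k\big)+O(e^{-cz}).
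\end{aligned}
\end{equation}
Each $F_k$ is a profile which involves only the $u_j,W_j$ with $j<k$. In particular $F_{-1}=0$ and, writing $W=W_{-1}$,
\begin{equation}\label{F0}
\begin{aligned}
F_0={}&\gamma_0\partial_zW+((b+W)\cdot\nabla_x)W+(W\cdot\nabla)b\\
&+(\partial_\tau-\partial_z^2)RW-(2\nu\cdot\nabla_x+\Delta\delta)\partial_zW .
\end{aligned}
\end{equation}
The normal components are absorbed by a pressure. Put $F'_{-1}=0$ and $P_{-1}=0$. For $k=0,1$, put $F_k'=F_k+\nabla_xP_{k-1}$ and $P_k=\int_z^\infty F_k'\cdot\nu$. If
\begin{equation}\label{Wk}
(\partial_\tau-\partial_z^2)W_k=-(F_k')_\tg,\qquad k=-1,0,1,
\end{equation}
then \eqref{layer} equals $-\nabla(\eps^{-1}P_0+P_1)+O(e^{-cz})$.

For a non-zero frequency in $\tau$, \eqref{Wk} has exactly one decaying solution with a given value at $z=0$. For the zero frequency, it has exactly one decaying solution. We accordingly define $W_k$ by \eqref{Wk} and
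\begin{equation}\label{rule}
\widetilde W_k|_0=-\chi(\widetilde g_k)_\tg,\qquad \langle W_k\rangle(z)=\int_z^\infty(z'-z)\langle F_k'\rangle_\tg(z')\,dz' .
\end{equation}
For $k\le1$, condition \eqref{bc} then reduces to
\begin{equation}\label{bc2}
g_k\cdot\nu=0,\qquad \langle g_k\rangle=-\langle W_k\rangle|_0\qquad\text{on }\partial\Omega .
\end{equation}
Observe that $\langle W_k\rangle$ is known before $u_k$ is chosen.

For $k=-1$, \eqref{bc2} holds. If $b=\sum_j\operatorname{Re}(b_je^{in_j\tau})$, then
\begin{equation}\label{stokeslayer}
W=-\chi\sum_j\operatorname{Re}\big((b_j)_\tg\,e^{in_j\tau-\sqrt{in_j}\,z}\big).
\end{equation}
By Proposition \ref{prop_dens}, the derivatives of $W$ and of $\partial_\tau^{-1}W$ of order at most four in $x$, and of any fixed order in $(t,\tau,z)$, are bounded by $C\eta e^{-z/2}$. The corresponding derivatives of $b$ and $\beta$ are bounded by $C\eta$ in $N$. Here $C$ depends neither on $\eta$ nor on the number of terms.

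\emph{Step 3: the mean flow.} For a smooth field $g$, the field $\ell(g)=\curl(\chi\delta\,g\times\nu)$ is admissible and equals $g_\tg$ on the wall. Let $\ell_0=-\ell(\langle W_0\rangle|_0)$. The second line of \eqref{F0} has mean zero and the first one is quadratic, so $\|\ell_0\|_{C^2(\ov{Q_T})}\le C\eta^2$.

We define $(v,h_0)$ as the solution of \eqref{drifted} with $X=\theta Z'$, $f=0$, initial state $U_*(0)$ and wall velocity $\ell_0$. To see that it exists on $[0,T]$, apply Proposition \ref{prop_LS} to the guess $U_*+(\ell_0,0)$, using the norms of parameter $\sqrt T$. The residual is $O(\eta)$, and the linearized operator differs by $O(\eta)$ from the fixed bijection associated with $U_*$. Hence the solution exists for small $\eta$, and
\begin{equation}\label{meanclose}
\|(v,h_0)(T)-U_*(T)\|_{H^1}\le C\eta .
\end{equation}
It coincides with $U_*$ near $t=0$, so it is smooth on $\ov{Q_T}$. From now on, the constants in $O(\cdot)$ may depend on $\eta$.

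\emph{Step 4: the guess for the velocity.} We define $u_0,W_0,u_1,W_1,u_2,W_2$, in this order, by \eqref{Wk}, \eqref{rule} and
\begin{align*}
u_0&=v+\theta Z_0-\PP^\perp RW_{-1}|_0,\\
u_1&=-\PP(\curl v\times\beta)-\PP^\perp RW_0|_0-\ell\big(\langle W_1\rangle|_0+\langle\PP RW_0|_0\rangle\big),\\
u_2&=-\PP\partial_\tau^{-1}\widetilde\Gamma-\PP^\perp RW_1|_0,\qquad W_2=-\chi(g_2)_\tg\,(1-z)e^{-z},
\end{align*}
where
$$
\Gamma=\partial_tu_0-\Delta u_0+\curl u_0\times u_0+\curl u_1\times b-(h_0\cdot\nabla)h_0 .
$$
The fields $\PP^\perp RW_k|_0$ are divergence-free gradients, and each $g_k$ is admissible. Condition \eqref{bc2} holds for $k=0$ by the boundary condition on $v$, and for $k=1$ thanks to the last term of $u_1$. Since $\int_0^\infty(1-z)e^{-z}dz=0$, all of \eqref{bc} is satisfied.

Write $\equiv$ for equality up to a gradient and a smooth field supported in $\ov{\omega_0}$. The fields $\partial_\tau b$, $\partial_tb$ and $\Delta b$ are $\equiv0$, and $\curl b$ is supported in $\omega_0$. As $(y^i\cdot\nabla)y^i\equiv\curl y^i\times y^i$, we find
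\begin{align*}
&y^i_t-\Delta y^i+(y^i\cdot\nabla)y^i-(h_0\cdot\nabla)h_0\\
&\qquad\equiv\eps^{-2}\partial_\tau u_0+\eps^{-1}(\partial_\tau u_1+\curl u_0\times b)+\partial_\tau u_2+\Gamma+O(\eps)\equiv\langle\Gamma\rangle+O(\eps).
\end{align*}
Up to a gradient, $\widetilde u_1=-\LL_\beta v$. By \eqref{average},
$$
\langle\curl u_1\times b\rangle\equiv\LL_Sv\equiv\curl v\times\theta Z'.
$$
The equation for $v$ now gives $\langle\Gamma\rangle\equiv0$. We define the control $f$ as the sum of the fields supported in $\ov{\omega_0}$ which were discarded in this computation.

\emph{Step 5: the guess for the magnetic field.} In the induction equation nothing can be discarded in $\omega_0$; this is why $u_0$ contains $\theta Z_0$. Gradients can still be discarded, because both components of $F(\ov U)$ are images under $\PP$.

Write $h_0\cdot\nu=\delta\mu$ in $N$, and consider the profile of mean zero
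$$
J=(W\cdot\nabla)h_0-(h_0\cdot\nabla_x)W-z\mu\,\partial_zW .
$$
Let $\Lambda$ be the tangential profile of mean zero such that
$$
(\partial_\tau-\kappa\partial_z^2)\Lambda=-J_\tg,\qquad \partial_z\Lambda|_0=0 .
$$
Set
$$
h_1=-[\beta,h_0],\qquad \Gamma'=[u_0,h_0]+[b,h_1],\qquad h_2=-\PP\partial_\tau^{-1}\widetilde{\Gamma'}-\PP^\perp R\Lambda|_0,
$$
and $B^i=h_0+\eps h_1+\eps^2h_2$. The field $B'=B^i+\eps\Lambda+\eps^2R\Lambda$ is admissible. On the wall, the term of order $\eps^0$ in $\curl B'\times\nu$ is $\curl h_0\times\nu+\partial_z\Lambda|_0=0$. Thus $\curl B'\times\nu=-\eps g$ there, where $g(x,t,\tau)$ is tangential, smooth and polynomial in $\eps$; we extend it to $N$ with the same properties. The field
$$
B''=\tfrac\eps2\curl\big(\chi\,\delta^2e^{-\delta/\eps}\,g\times\nu\big)
$$
is $\eps^2$ times a profile. On the wall it vanishes and satisfies $\curl B''\times\nu=\eps g$. We put $\ov B=B'+B''$ and $B^b=\ov B-B^i$. Then $\ov U=(\ov y,\ov B)$ has values in $D(A)$.

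By \eqref{average}, $\langle\Gamma'\rangle=[v+\theta Z_0+S,h_0]=[v+\theta Z',h_0]$. We also have $\partial_\tau h_1+[b,h_0]=0$. With the equation for $h_0$, this shows that
$$
B^i_t-\kappa\Delta B^i+[y^i,B^i]=\partial_\tau h_2+\partial_th_0-\kappa\Delta h_0+\Gamma'+O(\eps)
$$
is a gradient up to $O(\eps)$.

In $N$ we have $\ov y\cdot\nu=O(1+z)$ by \eqref{normal}. Since $h_1$ is tangent, $\ov B\cdot\nu=\eps z\mu+O(\eps^2(1+z))$. The remaining terms of the induction equation are therefore
\begin{align*}
B^b_t-\kappa\Delta B^b&=\eps^{-1}(\partial_\tau-\kappa\partial_z^2)\Lambda+O(e^{-cz}),\\
(y^b\cdot\nabla)B^i-(\ov B\cdot\nabla)y^b&=\eps^{-1}J+O(e^{-cz}),\\
(\ov y\cdot\nabla)B^b-(B^b\cdot\nabla)y^i&=O(e^{-cz}).
\end{align*}
Their sum is $\eps^{-1}(J\cdot\nu)\nu+O(e^{-cz})=-\nabla\int_z^\infty J\cdot\nu+O(e^{-cz})$. Finally, the Lorentz force satisfies $(\ov B\cdot\nabla)\ov B=(h_0\cdot\nabla)h_0+O(\eps+e^{-cz})$.

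\emph{Step 6: minimization.} We have shown that, for $X=0$ and the control $f$ of Step 4, $F(\ov U)$ is the projection of a field bounded by $O(\eps+e^{-c\delta/\eps})$. That field is $O(\eps^{5/6})$ in $L^{6/5}$ and $O(\eps^{1/2})$ in $L^2$. By \eqref{dual}, $\|F(\ov U)\|_\F=O(\eps^{1/3})$.

We check condition (a) of Proposition \ref{prop_lin} with $\xi=\eps\beta$ and $\zeta=\eps\partial_\tau^{-1}W$. By \eqref{hardy} and the bounds following \eqref{stokeslayer}, the quantity which must be less than $\eta_0$ is at most $C\eta$, with $C$ independent of $\eta$ and $\eps$. We assume $C\eta\le\eta_0$. The fields $y'=\ov y-\xi_t-\zeta_t$ and $\ov B$ are sums of smooth fields and profiles multiplied by non-negative powers of $\eps$. The other bounds thus hold with some $M=M(\eta)$.

For $t$ outside $\supp\theta_0$ all the correctors vanish and $\ov U=(v,h_0)$. Proposition \ref{prop_corr} and \eqref{meanclose} give a strong solution of \eqref{mhd}, issued from $U_*(0)$, such that
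$$
\|U(T)-U_*(T)\|_4\le C\eta+O(\eps^{1/12}).
$$
This proves the proposition. \cqfd

\section{The controllability results}\label{sec_control}

\subsection{Control of the velocity}

For $U\in\VV$ and $\sigma>0$, let $\RR_\sigma(U)$ be the set of values at times $t\le\sigma$ of the strong solutions of \eqref{mhd} issued from $U$, for all controls. With closures taken in $L^4$, set
$$
\RR(U)=\bigcap_{\sigma>0}\ov{\RR_\sigma(U)}.
$$

\begin{lemma}\label{lem_R}
Let $U'\in\RR(U)\cap\VV$ and $\sigma>0$. Then $U'$ belongs to the closure of $\RR_\sigma(U)$ in $\VV$, and $\RR_\sigma(U')\subset\ov{\RR_{2\sigma}(U)}$.
\end{lemma}
\Proof Apply (F2) to a sequence of $\RR_{\sigma/2}(U)$ which tends to $U'$ in $L^4$. For small $t>0$, the value at time $t$ of the uncontrolled solution issued from $U'$ lies in the closure of $\RR_\sigma(U)$ in $\VV$. Letting $t\to0$ gives the first claim. The second one then follows from (F1). \cqfd

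Let $\mathfrak G$ be the group generated by the flows of the fields in $\curl C_c^\infty(\Omega)^3$. Such a field can be equal to any constant vector near a point and be supported in a small ball. Hence any two points of a connected open subset of $\Omega$ are related by an element of $\mathfrak G$ which is the identity outside this subset.

\begin{prop}\label{prop_vel}
For every $U=(y,B)\in\VV$, we have $\RR(U)=L^4_\sigma\times\MM(U)$, where $\MM(U)$ is a closed subset of $L^4_\sigma$ which contains $B$ and is invariant under $\Phi_*$ for all $\Phi\in\mathfrak G$.
\end{prop}
\Proof Let $\mathsf m$ be one of the two continuous maps of $L^4_\sigma\times L^4_\sigma$
$$
(y,B)\mapsto(y+\PP\varphi,B),\qquad (y,B)\mapsto(\PP\Phi_\sharp y,\Phi_*B),
$$
where $\varphi\in C_c^\infty(\omega)^3$ and $\Phi$ is the time-one flow of $\curl\Psi$, $\Psi\in C_c^\infty(\Omega)^3$. Choose $\delta_0$ so that $\supp\Psi\subset\OO$. By Propositions \ref{prop_fast} and \ref{prop_osc}, $\mathsf m(U')\in\RR(U')$ for every regular state $U'$.

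Every point of $\RR(U)$ is a limit in $L^4$ of regular states $U'\in\RR_\sigma(U)$, obtained by appending a short uncontrolled evolution. For these, $\mathsf m(U')\in\ov{\RR_{2\sigma}(U)}$. Hence $\RR(U)$ is invariant under $\mathsf m$.

Since $\Phi_\sharp$ preserves gradients, the second formula defines an action of $\mathfrak G$. By conjugation, $\RR(U)$ is invariant under $(y,B)\mapsto(y+\PP\varphi,B)$ whenever $\varphi\in C_c^\infty(\Phi^{-1}(\omega))^3$ and $\Phi\in\mathfrak G$. The sets $\Phi^{-1}(\omega)$ cover $\Omega$, so a partition of unity extends this to all $\varphi\in C_c^\infty(\Omega)^3$. The corresponding fields $\PP\varphi$ are dense in $L^4_\sigma$, and $\RR(U)$ is closed. \cqfd

\subsection{Control of the magnetic field}

The maps $\Phi_*$ preserve the topology of the field lines. To leave an orbit of $\mathfrak G$ we must use the resistivity. We first show that it erases, in an arbitrarily short time, any perturbation in $\omega_0$ with a small vector potential, however large the perturbation itself may be.

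\begin{lemma}\label{lem_erase}
Let $B\in H^1\cap L^2_\sigma$.
\begin{itemize}
\item[(i)] On a short time interval, \eqref{mhd} has a strong solution issued from $(0,B)$ whose velocity vanishes in $\omega_0$.
\item[(ii)] Let $c_k$ be smooth fields, supported in a fixed compact subset of $\omega_0$, with $\|c_k\|_1\to0$. If $U\in\VV$ and $B+\curl c_k\in\MM(U)$ for all $k$, then $B\in\MM(U)$.
\end{itemize}
\end{lemma}
\Proof Let $\chi_2\in C_c^\infty(\omega)$ be equal to $1$ on $\omega_0$. For $y\in L^2_\sigma$, extended by zero to $\R^3$, put
$$
\mathcal Ty=y-\curl\big(\chi_2\curl(-\Delta)^{-1}y\big).
$$
This field is divergence-free, vanishes in $\omega_0$, and equals $y$ outside $\supp\chi_2$. The operator $\mathcal T$ is bounded for the norms of $L^2$, $H^1$ and $H^2$. Consider the auxiliary system
\begin{equation}\label{aux}
\left\{\begin{aligned}
&y'_t-\Delta y'+(y'\cdot\nabla)y'-(B'\cdot\nabla)B'+\nabla p'=0,\\
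&B'_t+\kappa\curl\curl B'=\curl(\mathcal Ty'\times B')+\rho,\qquad (y',B')(0)=(0,B),
\end{aligned}\right.
\end{equation}
with the divergence and boundary conditions of \eqref{mhd}. Local existence and continuous dependence in (F1) use only Sobolev estimates of the quadratic terms, so they hold for \eqref{aux}. Let $(y^\circ,B^\circ)$ be the solution for $\rho=0$, on a short interval $[0,\sigma]$.

The pair $(\mathcal Ty^\circ,B^\circ)$ satisfies the induction equation everywhere and the momentum equation outside $\supp\chi_2$. The defect in the latter is in $L^2$ and supported in $\omega$. We take it as the control, which proves (i).

For (ii), let $\chi_3\in C_c^\infty(\omega_0)$ be equal to $1$ near the compact set which supports the $c_k$. Using the heat semigroup of $\R^3$, put
$$
h_k=\curl(\chi_3e^{\kappa t\Delta}c_k),\qquad \rho_k=-(\partial_t-\kappa\Delta)h_k=\kappa\curl\big((2\nabla\chi_3\cdot\nabla+\Delta\chi_3)e^{\kappa t\Delta}c_k\big).
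$$
Away from the diagonal, the heat kernel and its derivatives are bounded up to $t=0$. Hence $\rho_k\to0$ uniformly. Also $h_k(\sigma)\to0$ uniformly. For large $k$, the solution $(y_k',B_k')$ of \eqref{aux} with $\rho=\rho_k$ therefore exists on $[0,\sigma]$, and it tends to $(y^\circ,B^\circ)$.

Since $\mathcal Ty_k'\times h_k=0$, the pair $(\mathcal Ty_k',B_k'+h_k)$ is, as in (i), a strong solution of \eqref{mhd} for some control. It starts from $(0,B+\curl c_k)\in\RR(U)\cap\VV$. Lemma \ref{lem_R} and the limit $k\to\infty$ give
$$
(\mathcal Ty^\circ,B^\circ)(\sigma)\in\ov{\RR_{2\sigma}(U)}.
$$
Letting $\sigma\to0$, we obtain $(0,B)\in\RR(U)$. \cqfd

Such perturbations are produced by a helical twist.

\begin{lemma}\label{lem_twist}
Let $B\in H^1\cap L^2_\sigma$ be smooth in $\omega_0$, let $e$ be a unit vector such that $e\cdot B\ne0$ almost everywhere in $\omega_0$, and let $\psi\in C_c^\infty(\omega_0)$. There are $\Phi_k\in\mathfrak G$ and smooth fields $c_k$, supported in a fixed compact subset of $\omega_0$, such that
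$$
(\Phi_k)_*B=B+\curl c_k,\qquad \|c_k-\psi e\|_1\to0 .
$$
\end{lemma}
\Proof Choose coordinates with $e=e_3$. The functions $a=\psi B_3/(B_3^2+1/n)$ satisfy $aB_3\to\psi$ in $L^1$ as $n\to\infty$. By a diagonal argument, it suffices to approximate $aB_3e_3$ for a fixed smooth $a$ supported in $\supp\psi$.

Let $a_1=2a$, and fix $a_2\in C_c^\infty(\omega_0)$ equal to $1$ on $\supp\psi$. Let $\Phi^t$ be the flow of
\begin{align*}
Z&=-k^{-3/2}\curl\big(a_2\cos kx_3,\ a_1\sin kx_3,\ 0\big)\\
&=k^{-1/2}\big(a_1\cos kx_3,\ a_2\sin kx_3,\ 0\big)+O(k^{-3/2}).
\end{align*}
We have $\partial_t\Phi^{-t}_*B=\curl\Phi^{-t}_\sharp(B\times Z)$ and $\LL_Z(B\times Z)=[Z,B]\times Z$. Hence $\Phi^{-1}_*B=B+\curl c_k$, where
$$
c_k=\int_0^1\Phi_\sharp^{-t}(B\times Z)\,dt=B\times Z+\int_0^1(1-t)\,(\nabla\Phi^t)^{\top}\big([Z,B]\times Z\big)\circ\Phi^t\,dt .
$$
This field is supported in $\supp a_2$. From
$$
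[Z,B]=k^{1/2}B_3\,(a_1\sin kx_3,\,-a_2\cos kx_3,\,0)+O(k^{-1/2})
$$
we get $[Z,B]\times Z=2aB_3e_3+O(k^{-1})$.

Let $D_k=\operatorname{diag}(1,1,k)$. All entries of $D_k\nabla Z\,D_k^{-1}$ are $O(k^{-1/2})$. By the variational equation, $D_k\nabla\Phi^tD_k^{-1}=I+O(k^{-1/2})$ for $0\le t\le1$. In particular
$$
\nabla\Phi^t=O(k^{1/2}),\qquad (\nabla\Phi^t)^{\top}e_3=e_3+O(k^{-1/2}).
$$
Since also $\Phi^t(x)=x+O(k^{-1/2})$, we conclude that $c_k=aB_3e_3+O(k^{-1/2})$ uniformly. \cqfd

\begin{prop}\label{prop_mag}
Let $U\in\VV$, and let $B\in\MM(U)\cap H^1$ be not identically zero in $\omega_0$. Then $B+\curl(\psi e)\in\MM(U)$ for all $\psi\in C_c^\infty(\omega_0)$ and all unit vectors $e$.
\end{prop}
\Proof The vectors $e$ for which $e\cdot B\not\equiv0$ in $\omega_0$ are dense and $\MM(U)$ is closed, so we consider only these. Let $U(t)=(y(t),B(t))$ be the solution given by Lemma \ref{lem_erase}(i). The field $B(t)$ solves the heat equation in $\omega_0$, so it is analytic there for $t>0$. For small $t$ we have $e\cdot B(t)\not\equiv0$ in $\omega_0$ by continuity, and thus $e\cdot B(t)\neq0$ almost everywhere in $\omega_0$.

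Apply Lemma \ref{lem_twist} to $B(t)$. By Proposition \ref{prop_vel}, $\MM(U(t))$ contains the fields
$$
B(t)+\curl(\psi e)+\curl(c_k-\psi e).
$$
By Lemma \ref{lem_erase}(ii), it contains $B(t)+\curl(\psi e)$. Using Lemma \ref{lem_R}, we find
$$
\big(0,B(t)+\curl(\psi e)\big)\in\RR(U(t))\subset\ov{\RR_{2t}(0,B)}\subset\ov{\RR_{4t}(U)}.
$$
It remains to let $t\to0$. \cqfd

\subsection{Main theorems and additional remarks}

\begin{theorem}\label{th_main}
Let $\Omega\subset\R^3$ be a smooth bounded connected open set, $\omega\subset\Omega$ a non-empty open set, and $\kappa,T>0$. Let $U_0=(y_0,B_0)$ and $U_T=(y_T,B_T)$ belong to $\VV$, with
$$
B_0\ne0,\qquad B_T-B_0\perp\mathcal K .
$$
For every $\sigma>0$ there is a control $f\in L^2(q_T)^3$ such that \eqref{mhd} has a strong solution on $[0,T]$ and
$$
\|y(T)-y_T\|_{H^1}+\|B(T)-B_T\|_{H^1}\le\sigma .
$$
\end{theorem}
\Proof We first show that $U_T\in\RR(U_0)$. Write $\MM=\MM(U_0)$, and let $\omega_1$ be an open ball with $\ov{\omega_1}\subset\omega_0$. An element of $\mathfrak G$ sends a point of $\supp B_0\cap\Omega$ into $\omega_1$. Thus $\MM\cap H^1$ contains a field $B^\circ$ which is not identically zero in $\omega_1$.

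The set $\Omega\setminus\ov{\omega_1}$ is connected. Hence each point of $\Omega$ is sent into $\omega_0$ by an element of $\mathfrak G$ which is the identity on $\omega_1$. Let $\Psi\in C_c^\infty(\Omega)^3$. A partition of unity gives a finite decomposition
$$
\curl\Psi=\sum_{i=1}^nh_i,\qquad h_i=(\Phi_i^{-1})_*\curl(\psi_ie^{(i)}),
$$
with such maps $\Phi_i$, functions $\psi_i\in C_c^\infty(\omega_0)$ and unit vectors $e^{(i)}$. If $B\in\MM\cap H^1$ is not identically zero in $\omega_1$, Proposition \ref{prop_mag} applies to $(\Phi_i)_*B$. By invariance of $\MM$, $B+sh_i\in\MM\cap H^1$ for every $s\in\R$.

By induction, $B^\circ+\sum_is_ih_i\in\MM$ provided no partial sum vanishes identically in $\omega_1$. This excludes only a finite union of proper affine subspaces of $\R^n$. As $\MM$ is closed, $B^\circ+\curl\Psi\in\MM$.

The annihilator of $\curl C_c^\infty(\Omega)^3$ in $(L^4_\sigma)'=L^{4/3}_\sigma$ consists of the curl-free fields. By elliptic regularity it equals $\mathcal K$. So $\MM$ contains every $B\in L^4_\sigma$ with $B-B^\circ\perp\mathcal K$. Since fluxes are conserved, $B^\circ-B_0\perp\mathcal K$. Hence $B_T\in\MM$, and $U_T\in\RR(U_0)$ by Proposition \ref{prop_vel}.

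It remains to arrive at time $T$ exactly. Adding a small curl to $B_T$ and decreasing $\sigma$, we may assume that $\sigma<\|B_T\|_{H^1}$. By (F1) there are $\rho,t_0>0$ such that uncontrolled solutions which start within $\rho$ of $U_T$ in $\VV$ stay within $\sigma$ of it during the time $t_0$.

Suppose that at a time $t<T$ the magnetic field is non-zero, as it is for $t=0$. By the first part of the proof and Lemma \ref{lem_R}, we can reach a state within $\rho$ of $U_T$ at a time $t'<T$. We then take $f=0$ until the time $\min(t'+t_0,T)$. The state is now within $\sigma$ of $U_T$, so its magnetic field is again non-zero. After finitely many such steps we arrive at time $T$. \cqfd

\begin{theorem}\label{th_null}
Let $\Omega$ be simply connected. For every $T>0$, the conclusion of Theorem \ref{th_badra} holds for all $U_0\in\VV$, without any smallness assumption.
\end{theorem}
\Proof We have $0\in\RR(U_0)$. This follows from the preceding proof if $B_0\ne0$, and from Proposition \ref{prop_vel} if $B_0=0$. Let $\rho$ be given by Theorem \ref{th_badra} for the time $T/2$. By Lemma \ref{lem_R}, a state of norm less than $\rho$ in $\VV$ is reached before the time $T/2$, with $g=0$. We apply Theorem \ref{th_badra} and then extend the solution and the controls by zero. \cqfd

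\begin{remark}
Theorem \ref{th_main} is a three-dimensional phenomenon. In a simply connected planar domain, $B=\nabla^\perp a$, where $a$ vanishes on the wall and solves $a_t+y\cdot\nabla a=\kappa\Delta a$. By the maximum principle, no force can increase $\|a\|_\infty$, so the analogous statement is false.
\end{remark}

\begin{remark}
Gradients were discarded from the magnetic residual in Step 5 of Proposition \ref{prop_osc}, but no artificial pressure results. For $U\in D(A)$, the fields $\curl\curl B$ and $\curl(y\times B)$ already belong to $L^2_\sigma$. A zero of $E$ therefore satisfies the induction equation of \eqref{mhd} itself.
\end{remark}

\begin{remark}
Our use of the algorithm differs from that of \cite{LMM} in two ways. The control comes with the initial guess and is not changed by the iterations. Convergence is proved from the guesses of Section \ref{sec_guess}, not from an arbitrary element of $\A$.
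\end{remark}

\section{Conclusion and perspectives}\label{sec_concl}

We have determined the closure of the reachable set of the three-dimensional MHD system driven by one localized mechanical force. When the initial magnetic field is not zero, this closure is, for every positive time, the whole affine subspace of $\VV$ fixed by the magnetic fluxes. No geometric condition on $\Omega$ or $\omega$ and no smallness of the data are needed. The least-squares method applies because the linearized system admits a uniform estimate around oscillations which are large in the interior but small near the wall.

Three questions are not settled here. The first is exact controllability, by the force alone, to trajectories with a non-zero magnetic field; Theorem \ref{th_null} uses a magnetic control in its last stage. The second is the cost of the control. Proposition \ref{prop_dens} is not quantitative, and a stability estimate for Lemma \ref{lem_uc} would be needed before any numerical implementation. The third is the case of an insulating exterior, where the field crosses the wall. The proof of Proposition \ref{prop_lin} uses the condition $B\cdot\nu=0$ and would then have to be changed.

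\end{document}
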